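\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\paragraph}[1]{\bigskip\noindent\emph{#1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\vT}{\mathsf{T}}
\newcommand{\vH}{\mathsf{H}}
\newcommand{\vD}{\mathsf{D}}
\newcommand{\vU}{\mathsf{U}}
\newcommand{\vX}{\mathsf{X}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}

\begin{document}
\title{Directed Paths and the Isomorphism Problem for Automatic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two automatic groups are isomorphic,
even among torsion-free groups with a finite two-dimensional classifying space.
We first encode counter machines as equations between two injective morphisms of
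free groups. A local condition, reminiscent of non-positive curvature for precubical
sets, forces every solution to be a \emph{directed} path, and thus a computation.
We then associate to each equation two groups which are isomorphic exactly when it
has a solution. Finally, we show that these groups are automatic, by constructing
canonical paths along which a displacement of the endpoint propagates backwards
without growing and without accumulating delay.
\end{abstract}

\maketitle
\tableofcontents

An automatic group is a group whose elements have normal forms that can be
recognized, and multiplied by generators, using finite automata~\cite{ECHLPT}.
Many questions about such a group can be answered effectively: its word problem is
solvable in quadratic time, and the automata can be computed from any finite
presentation. Whether one can also decide if two automatic groups are isomorphic
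has been asked since the beginning of the theory~\cite{ECHLPT,Farb}; see
also~\cite{Bridson} and the survey~\cite{Rees}. The main result of this article
is that \emph{the isomorphism problem for automatic groups is undecidable}
(Theorem~\ref{thm:main}). Throughout, automatic means synchronously automatic.

\paragraph{The closing property.}
Goubault and Mimram~\cite{GM} show that,
under local conditions expressing non-positive curvature, two directed paths in a
precubical set which are homotopic are already related by a directed homotopy:
permitting transitions to be reversed creates no new relation. One of their
conditions says that each of the four corners of a square determines the square.
Their proof builds canonical forms and moves one generator at a time through them.

Our argument resembles theirs in two respects, although no theorem of~\cite{GM} is
invoked.
\begin{enumerate}
\item A step of a transducer can be drawn as a square, whose sides are the old
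state, the new state, the input and the output. An equation in a free group lets
the transducer run backwards as well as forwards. We impose a counterpart of the
condition on the four corners, and deduce that solutions only run forwards.
\item To obtain normal forms, we move one edge at a time through a canonical path.
At every stage the edge either disappears, or passes through as a single edge at
no cost in time. This is what makes the normal forms synchronous.
\end{enumerate}

\paragraph{Related work.}
The isomorphism problem is decidable for hyperbolic groups~\cite{Sela,DGu} and for
toral relatively hyperbolic groups~\cite{DGr}, which are automatic. It was known
to be undecidable in two larger classes: asynchronously automatic
groups~\cite{BGSS}, through examples of Miller~\cite{Miller}, and combable groups,
by a theorem of Bridson~\cite{Bridson}. These are the closest earlier results known
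to us. The first gives up synchronicity, and the second gives up regularity.

Our equations are instances of the generalized Post correspondence problem for
free groups, for which we refer to~\cite{CL}. Viewing their solutions as paths
between differences of words is due to Goldstein and Turner~\cite{GT}. We also
recall an announcement by A.~Carvalho that the homogeneous problem is undecidable
when one of the two morphisms is injective; we have not consulted it and do not
use it. The arithmetic coding of machines comes from Minsky and
Conway~\cite{Minsky,Conway}, and recording a history in order to retrace it comes
from reversible computation~\cite{Bennett}. Ruohonen~\cite{Ruohonen} used reversible
machines for injective morphisms of free monoids, and the use of determinism to
neutralize reversed steps goes back to Post~\cite{Post}. Pushing elements of edge
groups along a normal form is the standard approach to amalgams~\cite{BGSS}. Gluing
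along the diagonal of a product is reminiscent of Wise's non-Hopfian automatic
group~\cite{Wise}, and the alternation in Definition~\ref{def:crossing} is inspired
by Gray codes.

\paragraph{Contents of the article.}
We introduce transducers (Section~\ref{sec:transducers}) and use them to obtain
undecidable equations (Section~\ref{sec:machines}). We then define our groups
(Section~\ref{sec:groups}) and relate their isomorphisms to these equations
(Section~\ref{sec:iso}). Next, we describe a space on which they act
(Section~\ref{sec:space}), construct canonical walks in it
(Section~\ref{sec:walks}) and show that those form a regular language
(Section~\ref{sec:regular}). The main theorem follows in Section~\ref{sec:main}.
We freely use Bass--Serre theory~\cite{Serre} and Stallings
graphs~\cite{Stallings}.

\section{When solutions of equations are directed}

\subsection{Transducers}\label{sec:transducers}
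We write $\FF$ for the free group on $a$ and $b$.

\begin{defi}
A \textbf{transducer} is a finite connected directed graph with a distinguished
loop $\lambda_q$ at each vertex $q$, whose other edges are called
\emph{transitions}, together with two labelings $f_1,f_2$ of the edges of the form
\[
f_i(\lambda_q)=a^{k_i(q)},\qquad f_i(e)=a^{\alpha_i(e)}\,b\,a^{\beta_i(e)}
\quad\text{for a transition $e$},
\]
where $k_i(q)\geq1$. It has the \textbf{closing property} when, for each
$i\in\{1,2\}$ and each vertex $q$,
\begin{enumerate}
\item the $\alpha_i(e)$, for $e$ leaving $q$, are pairwise distinct modulo $k_i(q)$,
\item the $\beta_i(e)$, for $e$ entering $q$, are pairwise distinct modulo $k_i(q)$.
\end{enumerate}
\end{defi}

We think of $f_1$ as the input and of $f_2$ as the output. A path may take edges
backwards, in which case their labels are inverted. It is \emph{reduced} when no
edge is immediately followed by its reverse, and \emph{directed} when all its
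transitions are taken forwards. The \emph{sign sequence} of a path lists the
directions $\pm$ of its transitions. The sign sequence of an element of $\FF$ lists
the exponents of the letters $b^{\pm1}$ in its reduced word.

\begin{lem}\label{lem:signs}
In a transducer with the closing property, a reduced path $x$ has the same sign
sequence as $f_1(x)$ and $f_2(x)$. Moreover, $f_1$ and $f_2$ are injective on the
fundamental group of the transducer.
\end{lem}
\begin{proof}
A subpath $e\,\lambda_q^m\,e'^{-1}$ produces the factor
$b\,a^{\beta_i(e)+mk_i(q)-\beta_i(e')}\,b^{-1}$. The exponent of $a$ vanishes only
if $e=e'$ and $m=0$, which is excluded in a reduced path. The case of
$e^{-1}\lambda_q^m\,e'$ is the same, with $\alpha_i$ in place of $\beta_i$. Thus no
letter $b^{\pm1}$ cancels. A non-empty reduced path without transitions is some
$\lambda_q^m$ with $m\neq0$, and its labels are also non-trivial.
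\end{proof}

\begin{lem}\label{lem:directed}
Consider a transducer with the closing property and $w,w'\in\FF$ with sign
sequence $(+,+)$. Let $x$ be a reduced path with at least two transitions, at least
one of which is taken forwards. If $w\,f_2(x)=f_1(x)\,w'$, then $x$ is directed.
\end{lem}
\begin{proof}
Let $(\epsilon_1,\dots,\epsilon_k)$ be the sign sequence of $x$. When the product
$wf_2(x)$ is reduced, some number $j\leq2$ of letters $b$ of $w$ cancel, and then
$\epsilon_1,\dots,\epsilon_j$ are negative. Counting the remaining letters
$b^{\pm1}$ shows that the same number cancel in $f_1(x)w'$. By
Lemma~\ref{lem:signs},
\[
(\underbrace{+,\dots,+}_{2-j},\epsilon_{j+1},\dots,\epsilon_k)
=(\epsilon_1,\dots,\epsilon_{k-j},\underbrace{+,\dots,+}_{2-j}).
\]
If $j=1$, the first terms disagree. If $j=2$, the sequence has period two and starts
with two negative signs, so no transition is taken forwards. Hence $j=0$, and the
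sequence has period two and starts with two positive signs.
\end{proof}

\subsection{Encoding counter machines}\label{sec:machines}
A two-counter machine has finitely many states. Each of them is either halting, or
increments a counter, or tests a counter and decrements it if it is non-zero. It is
undecidable whether such a machine halts when started with empty
counters~\cite{Minsky}. We fix a machine with states $0,\dots,n_s-1$, at least one
of which is halting.

We code the state $q$ with counter values $i,j$ by $n=n_s2^i3^j+q$, and we put
$M=6n_s$. Write $n=Mm+r$ with $0\leq r<M$. The residue $r$ determines $q$ and the
class of $2^i3^j$ modulo $6$, and hence the next step. This step multiplies $2^i3^j$
by one of $1,2,3,\frac12,\frac13$ and changes $q$. Call $r$ \emph{halting} when $q$
is. For non-halting $r$, there are thus integers $l_r\geq1$ and $s_r\geq0$ such that
the next code is
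\[
\psi(Mm+r)=l_rm+s_r.
\]
We write $n_0$ for the initial code.

The first half of our transducer has vertices $\vT$ and $\vU$, vertices $\vH_r$ and
$\vD_r$ for each non-halting $r$, and a vertex $\vX_r$ for each halting $r$. Its
edges, with their labels $(f_1,f_2)$, are as follows.
\[
\begin{array}{ll@{\qquad\qquad}ll}
\lambda_{\vT}&(a^M,\,a^M)&\vT\to\vH_r&(a^rb,\;a^rb)\\
\lambda_{\vH_r}&(a,\,a^M)&\vH_r\to\vD_r&(b,\;a^rb)\\
\lambda_{\vD_r}&(a^M,\,a^{l_r})&\vD_r\to\vU&(a^rba^r,\;a^{s_r}ba^r)\\
\lambda_{\vU}&(a^M,\,a^M)&\vU\to\vT&(b,\;b)\\
\lambda_{\vX_r}&(a,\,a)&\vT\to\vX_r&(a^rb,\;a^rb)
\end{array}
\]
The second half is its mirror image. Let $w\mapsto w^*$ be the anti-automorphism of
$\FF$ fixing $a$ and $b$. We add a vertex $\bar q$ for each vertex $q$, except that
$\bar\vX_r=\vX_r$. For each edge $e:q\to q'$ other than the loops $\lambda_{\vX_r}$,
we add an edge $\bar e:\bar q'\to\bar q$ labeled $(f_2(e)^*,f_1(e)^*)$. We call the
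resulting transducer $\Theta$.

It has the closing property. Indeed, the only cases with several transitions are
those leaving $\vT$ or $\bar\vU$ and those entering $\vU$ or $\bar\vT$. In these
cases the relevant exponents are distinct residues $r$ modulo $M$.

\begin{prop}\label{prop:machine}
Let $w_0=a^{n_0}bb$. The machine halts if and only if there is a path $x$ from $\vT$
to $\bar\vT$ in $\Theta$ such that $w_0\,f_2(x)=f_1(x)\,w_0^*$.
\end{prop}
\begin{proof}
Say that a path $x$ from $q$ to $q'$ takes $(q,w)$ to $(q',f_1(x)^{-1}wf_2(x))$. Let
$n=Mm+r$ and $h\geq0$. If $r$ is non-halting, we can go through $\vT,\vH_r,\vD_r,\vU$,
taking their loops $m,h,m,h$ times respectively. This gives
\begin{align*}
(\vT,a^nba^hb)&\to(\vH_r,a^hba^nb)\to(\vD_r,a^nba^{Mh+r}b)\\
&\to(\vU,a^{Mh}ba^{\psi(n)}ba^r)\to(\vT,a^{\psi(n)}ba^{Mh+r}b).
\end{align*}
If $r$ is halting, we reach $(\vX_r,a^hba^nb)$ instead. So, if the machine halts,
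some path in the first half takes $(\vT,w_0)$ to a pair $(\vX_r,w)$ with
$w=a^hba^nb$. The path $\lambda_{\vX_r}^h$ takes this pair to $(\vX_r,w^*)$.
Whenever an edge $e$ takes $(q,v)$ to $(q',v')$, its mirror image takes
$(\bar q',v'^*)$ to $(\bar q,v^*)$. The mirror image of our first path therefore
leads to $(\bar\vT,w_0^*)$, as required.

Conversely, let $x$ be a solution, which we may suppose reduced. It passes through
some $\vX_r$, and first arrives at such a vertex by a forward transition from $\vT$.
By Lemma~\ref{lem:directed}, it is directed. Write
\[
f_1(x)=a^{i_0}ba^{i_1}\cdots ba^{i_k},\qquad f_2(x)=a^{o_0}ba^{o_1}\cdots ba^{o_k}.
\]
We say that $x$ reads $i_j$ and writes $o_j$ during its $j$-th stay at a vertex. The
equation gives $i_0=n_0$, $i_1=0$ and $i_{j+2}=o_j$. The table shows the following,
for any integer number of loops.
\begin{itemize}
\item At $\vT$, a path which reads $n$ writes $n$, and leaves towards $\vH_r$ or
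$\vX_r$, where $r$ is the residue of $n$.
\item At $\vH_r$, a path which reads $h$ writes $Mh+r$.
\item At $\vD_r$, a path which reads $Mm+r$ writes $l_rm+s_r$.
\item At $\vU$, a path writes what it reads.
\end{itemize}
By induction, until $x$ reaches some $\vX_r$, the numbers it reads at $\vT$ are
$n_0$, $\psi(n_0)$, $\psi^2(n_0)$, and so on. One of them thus has a halting residue.
\end{proof}

\begin{thm}\label{thm:equation}
There is no algorithm which, given a finitely generated free group $F$, two
injective morphisms $f_1,f_2:F\to\FF$ and $c\in\FF$, decides whether the equation
\begin{equation}\label{eq:main}
f_1(x)=f_2(x)\,c
\end{equation}
has a solution $x\in F$.
\end{thm}
\begin{proof}
Take $F=\pi_1(\Theta,\vT)$ and fix a path $\gamma$ from $\vT$ to $\bar\vT$. Up to
reduction, the paths from $\vT$ to $\bar\vT$ are the $x\gamma$ with $x\in F$. The
equation of Proposition~\ref{prop:machine} becomes
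\[
f_1(x)=\bigl(w_0f_2(x)w_0^{-1}\bigr)\,c,\qquad
c=w_0\,f_2(\gamma)\,(w_0^*)^{-1}f_1(\gamma)^{-1}.
\]
Both $f_1$ and $w_0f_2w_0^{-1}$ are injective by Lemma~\ref{lem:signs}, and all these
data are computable from the machine.
\end{proof}

\section{From equations to isomorphisms}

\subsection{Groups glued along diagonals}\label{sec:groups}
Let $A$ and $E$ be non-abelian finitely generated free groups, and let
$g_1,g_2:A\to E$ be injective morphisms. Let $B=A^{(1)}*A^{(2)}$ be the free product
of two copies of $A$, the copies of $x\in A$ being written $x^{(1)}$ and $x^{(2)}$.
We put
\[
Q=A\times B,\qquad K_i=\{(x,x^{(i)})\mid x\in A\}\leq Q.
\]

\begin{defi}
The group $G(g_1,g_2)$ is generated by $Q$, $E$ and a letter $t$, subject to the
relations
\[
t_i\,(x,x^{(i)})\,t_i^{-1}=g_i(x)\qquad(x\in A,\ i=1,2),
\]
where $t_1=1$ and $t_2=t$.
\end{defi}

This is the fundamental group of a graph of groups with two vertices and two edges.
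A finite presentation is obtained by letting $x$ range over a basis. The associated
graph of spaces is made of a product of two roses, a rose, and two products of a
rose with an interval. It is a finite aspherical $2$-complex, so the group is
torsion-free. The Bass--Serre tree is bipartite, with \emph{$Q$-vertices} and
\emph{$E$-vertices}. We write $v_Q$ for the vertex stabilized by $Q$.

\begin{lem}\label{lem:cyclic}
If a path in the Bass--Serre tree is reduced and has a $Q$-vertex in its interior,
then its pointwise stabilizer is cyclic (possibly trivial).
\end{lem}
\begin{proof}
Consider two distinct edges $K_i$ and $qK_j$ at $v_Q$, with $q=(d,d')$. Suppose that
$(x,x^{(i)})=q\,(y,y^{(j)})\,q^{-1}$ with $y\neq1$. In the free product $B$, the
second coordinate forces $i=j$ and $d'=e^{(i)}$ for some $e\in A$. Then
$dyd^{-1}=x=eye^{-1}$. As the edges are distinct, $d\neq e$. So $y$ lies in the
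centralizer of $d^{-1}e$, which is cyclic.
\end{proof}

\begin{lem}\label{lem:Q}
Let $G=G(g_1,g_2)$ and $G'=G(g_1',g_2')$, with the same $A$ and $E$. If these groups
are isomorphic, there is an isomorphism $\phi:G\to G'$ such that $\phi(Q)=Q$ and
$\phi$ preserves the two factors $A$ and $B$ of $Q$.
\end{lem}
\begin{proof}
Let $\phi$ be any isomorphism, and let $Q$ act through $\phi$ on the tree of $G'$.
Suppose that an element of one factor is hyperbolic. The other factor commutes with
it, and so acts on its axis by translations. The commutator subgroup of that factor
then fixes the axis pointwise, contradicting Lemma~\ref{lem:cyclic}. Thus both
factors consist of elliptic elements. Being finitely generated, each has a fixed
vertex, and since they commute they have a common one. This is a $Q$-vertex, because
$E$ does not contain $\mathbb Z^2$.

After a conjugation, we thus have $\phi(Q)\leq Q$. Likewise $\phi^{-1}(Q)$, which
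contains $Q$, fixes a vertex of the tree of $G$. Edge groups are free, so $Q$ fixes
only $v_Q$. Hence $\phi(Q)=Q$. The union of the two factors is the set of elements of
$Q$ with non-abelian centralizer in $Q$. So $\phi$ permutes the factors, and it
preserves them because their ranks differ.
\end{proof}

\subsection{Detecting solutions}\label{sec:iso}
Fix injective morphisms $f_1,f_2:F\to\FF$. Choose a prime $p$ greater than the
numbers of vertices of the Stallings graphs of $f_1(F)$ and $f_2(F)$. With two new
letters $\sigma$ and $\tau$, we put
\[
A=F*\langle\sigma\rangle*\langle\tau\rangle,\qquad
E=\FF*\langle\sigma\rangle*\langle\tau\rangle.
\]
Given $c\in\FF$, let $g_1$ and $g_2^c$ extend $f_1$ and $f_2$ respectively, by
\[
g_1(\sigma)=g_2^c(\sigma)=\sigma^p,\qquad g_1(\tau)=\tau^p,\qquad
g_2^c(\tau)=c\,\tau^pc^{-1}.
\]
These morphisms are injective, and we write $G_c=G(g_1,g_2^c)$.

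The roots of $g_i(\sigma)$ and $g_i(\tau)$ will allow us to recognize $\sigma$ and
$\tau$. Call an element of $A$ or $E$ \emph{special} when it is conjugate into
$\langle\sigma\rangle$ or $\langle\tau\rangle$.

\begin{lem}\label{lem:special}
Let $g$ be $g_1$ or $g_2^c$.
\begin{enumerate}
\item An element $x\in A$ is special if and only if $g(x)$ is.
\item If $w\in E\setminus g(A)$ and $w^p\in g(A)$, then $w$ is special.
\end{enumerate}
\end{lem}
\begin{proof}
The automorphism of $E$ which conjugates $\tau$ by $c$ and fixes the other generators
preserves special elements, so we may suppose $c=1$. The Stallings graph of $g(A)$
is then that of $f_i(F)$ with two cycles, labeled $\sigma^p$ and $\tau^p$, attached
at the base vertex. All edges labeled $\sigma$ or $\tau$ lie on these cycles, which
gives~(1).

For (2), write $w=uw_1u^{-1}$ in reduced form, with $w_1$ cyclically reduced. The
word $w_1^p$ labels a loop at the endpoint of $u$, whereas $w_1$ does not. As $p$ is
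prime, the $p$ successive copies of $w_1$ start at distinct vertices. Since the graph
is folded, the same holds for every cyclic permutation of $w_1$. If $w_1$ only
involves $a$ and $b$, this contradicts the choice of $p$. If it involves letters from
two of the sets $\{a,b\}$, $\{\sigma\}$, $\{\tau\}$, then some cyclic permutation
starts and ends with letters from different sets. All its copies must then start at
the base vertex, which is again a contradiction. So $w_1$ is a power of $\sigma$ or
of~$\tau$.
\end{proof}

\begin{lem}\label{lem:roots}
Suppose that $\gamma=(y,y')\in Q$ is a $p$-th power in $G_c$, and that $y$ is not a
$p$-th power in $A$. Then $y$ is special.
\end{lem}
\begin{proof}
Write $\gamma=\rho^p$. The element $\rho$ is elliptic and does not lie in $Q$. Let
$v$ be the vertex fixed by $\rho$ which is nearest to $v_Q$. Then $\gamma$ fixes the
path from $v_Q$ to $v$, while $\rho$ does not fix its last edge. Roots are unique in
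free groups, so an element of $Q$ whose $p$-th power lies in $K_i$ lies itself in
$K_i$. Therefore $v$ is an $E$-vertex. By Lemma~\ref{lem:special}(2), $\gamma$ is
special in the stabilizer of $v$.

Say that an element of $Q$ is special when its first coordinate is. Being special is
invariant under conjugation in $Q$ and in $E$, so it makes sense in every vertex
stabilizer. By Lemma~\ref{lem:special}(1), an element fixing an edge is special at
one end if and only if it is special at the other. We conclude by following the path
back to $v_Q$.
\end{proof}

\begin{thm}\label{thm:iso}
The groups $G_1$ and $G_c$ are isomorphic if and only if
equation~\eqref{eq:main} has a solution.
\end{thm}
\begin{proof}
Suppose that $f_1(x)=f_2(x)c$. Let $\alpha$ be the automorphism of $A$ with
$\alpha(\tau)=x\tau x^{-1}$, and let $\beta$ be the automorphism of $E$ with
$\beta(\tau)=f_1(x)\tau f_1(x)^{-1}$, the other free factors being fixed. Then
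$\beta g_1=g_1\alpha$ and $\beta g_2^1=g_2^c\alpha$. We obtain an isomorphism
$G_1\to G_c$ by using $\alpha\times(\alpha*\alpha)$ on $Q$, using $\beta$ on $E$, and
fixing $t$.

Conversely, let $\phi:G_1\to G_c$ be as in Lemma~\ref{lem:Q}, and write $g_2$ for
$g_2^c$. In $G_1$ we have
\[
(\sigma,\sigma^{(1)})=\sigma^p=t\,(\sigma,\sigma^{(2)})\,t^{-1},\qquad
(\tau,\tau^{(1)})=\tau^p=t\,(\tau,\tau^{(2)})\,t^{-1},
\]
where the middle terms are in $E$. Applying $\phi$, we get $s=\phi(t^{-1})\notin Q$
and elements of $Q$ satisfying
\[
s\,(y_k,d_k)\,s^{-1}=(y_k,d_k')\qquad(k=1,2).
\]
Here $y_1,y_2$ belong to a common basis of $A$, each $(y_k,d_k)$ is a $p$-th power in
$G_c$, and $d_1$ is not conjugate to $d_1'$ in $B$.

The two elements $(y_k,d_k)$ generate a non-cyclic group which fixes both $v_Q$ and
$s^{-1}v_Q$. By Lemma~\ref{lem:cyclic}, these vertices are at distance two. Hence
\[
s=q'\,t_j^{-1}\,e\,t_i\,q^{-1}
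\]
for some $q,q'\in Q$, $e\in E$ and $i,j\in\{1,2\}$, with
$(y_k,d_k)\in qK_iq^{-1}$ and $(y_k,d_k')\in q'K_jq'^{-1}$. We may multiply $q$ and
$q'$ on the right by elements of $K_i$ and $K_j$, changing $e$ accordingly. We can
thus suppose that their first coordinates are trivial. Then
\[
(y_k,d_k)=q\,(y_k,y_k^{(i)})\,q^{-1},\qquad(y_k,d'_k)=q'\,(y_k,y_k^{(j)})\,q'^{-1},
\]
and so $e\,g_i(y_k)\,e^{-1}=g_j(y_k)$. Since $d_1$ and $d_1'$ are not conjugate,
$i\neq j$. Inverting $e$ if necessary, we obtain
\begin{equation}\label{eq:conj}
g_1(y_k)=e\,g_2(y_k)\,e^{-1}\qquad(k=1,2).
\end{equation}

By Lemma~\ref{lem:roots}, $y_1$ and $y_2$ are special. As they belong to a common
basis, one is conjugate to $\sigma^{\pm1}$ and the other to $\tau^{\pm1}$. We may
exchange them, invert them, and conjugate them simultaneously, at the cost of
changing $e$. So we may suppose that $y_1=\sigma$ and $y_2=w\tau w^{-1}$ for some
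$w\in A$. For $k=1$, equation~\eqref{eq:conj} gives $e\in\langle\sigma\rangle$. For
$k=2$, it gives $g_1(w)\in e\,g_2(w)\,c\,\langle\tau\rangle$. Killing $\sigma$ and
$\tau$ yields $f_1(x)=f_2(x)c$, where $x$ is the image of $w$ in $F$.
\end{proof}

\section{A synchronous canonical form}

We return to arbitrary injective morphisms $g_1,g_2:A\to E$, and show that
$G=G(g_1,g_2)$ is automatic. We use the standard criterion
\cite[Theorem~2.3.5]{ECHLPT}. Suppose given a finite alphabet mapping onto a
symmetric generating set of $G$, and a regular language mapping onto $G$. Suppose
also that any two of its words whose values are equal, or differ on the right by a
generator, label paths which stay uniformly close at equal times. Then $G$ is
automatic.

\subsection{Pieces and seams}\label{sec:space}
Let $T$ be the Cayley tree of $E$, and let $T_i$ be the smallest subtree containing
the vertices $g_i(A)$. The group $A$ acts freely on $T_i$ through $g_i$, with finite
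quotient graph $\Gamma_i$. We choose an $A$-equivariant map $\pi_i$ from the vertices
of $T_i$ to $A$. It is Lipschitz.

Let $S$ be the universal cover of the wedge $\Gamma_1\vee\Gamma_2$ at the base
vertices. It is a tree on which $B$ acts freely. The components of the preimages of
$\Gamma_1$ and $\Gamma_2$ are called \emph{sheets}, and two distinct sheets share at
most one vertex. We identify $T_i$ with the sheet through the base vertex stabilized
by $A^{(i)}$.

Let $Y$ be the product graph of the Cayley tree of $A$ and of $S$. The group $Q$ acts
freely on it. The \emph{diagonal}
\[
\Delta_i=\{(\pi_i(v),v)\mid v\text{ a vertex of }T_i\}
\]
has stabilizer $K_i$. Each translate of $\Delta_i$ lies over a sheet. Those lying
over $T_i$ are the sets $\{(x\pi_i(v),v)\mid v\in T_i\}$, for $x\in A$.

\begin{defi}
The graph $X$ is obtained from the disjoint union of $G\times_QY$ and $G\times_ET$ by
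adding an edge, called a \emph{bridge}, between $\gamma\cdot(\pi_i(v),v)$ and
$\gamma t_i^{-1}\cdot v$, for all $\gamma\in G$, $i\in\{1,2\}$ and vertices $v$ of
$T_i$. The copies of $Y$ and $T$ are called \emph{product pieces} and \emph{tree
pieces}.
\end{defi}

The graph $X$ is connected and locally finite. The group $G$ acts freely on its
vertices, with finitely many orbits. The pieces correspond to the vertices of the
Bass--Serre tree. The bridges over one edge of that tree are indexed by the vertices
of a copy of $T_i$, which we call a \textbf{seam}. We identify a vertex of a seam with
either end of its bridge, according to the piece under consideration. A seam thus
appears as a subtree of a tree piece, and as a translate of a diagonal in a product
piece. \emph{Adjacency on a seam} always refers to the tree structure of $T_i$.

A \emph{walk} is a finite sequence of vertices of $X$, in which repetitions are
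allowed. Its \emph{duration} is its number of steps. All our walks will have steps of
bounded length, where \emph{bounded} means bounded by a constant depending only on the
data fixed in this subsection. Two walks are \emph{close} when their durations differ
by a bounded amount and their positions at equal times are at bounded distance, a
finished walk staying at its endpoint. Concatenating a bounded number of pairs of
close walks gives close walks.

Finally, let $\Lambda\geq1$ be an integer bounding the distances $d(v,\kappa v)$ in
$T_i$. Here $i,j\in\{1,2\}$, the vertex $v\in T_i$ satisfies $\pi_i(v)=1$, and
$\kappa=\pi_j(s)^{-1}\pi_j(s')$ for adjacent vertices $s,s'$ of $T_j$. There are
finitely many such $v$ and $\kappa$. We put
\[
N=4\Lambda+2.
\]

\subsection{Canonical walks}\label{sec:walks}
We first describe how to reach a vertex of a piece from one of its seams.

\begin{defi}\label{def:approach}
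Let $\Sigma$ be a seam of a piece and let $y$ be a vertex of this piece. We define a
vertex $z_\Sigma(y)$ of $\Sigma$, called the \emph{gate}, and a walk
$\omega_\Sigma(y)$ from the gate to $y$, called the \textbf{approach}. Its duration
is written $\ell_\Sigma(y)$.

In a tree piece, the gate is the vertex of $\Sigma$ nearest to $y$, and the approach
is the geodesic.

In a product piece, we translate so that $\Sigma=\Delta_i$, and we write $y=(x,s)$.
Let $v$ be the vertex of the sheet $T_i$ nearest to $s$. In $T_i$, put
\[
u=x\,\pi_i(v)^{-1}\cdot v,\qquad m=\lfloor d(v,u)/N\rfloor,
\]
so that $\pi_i(u)=x$. The gate is the vertex $z$ of $[v,u]$ at distance $m$ from $v$.
For $0\leq k\leq m$, let $v_k\in[z,v]$ and $u_k\in[z,u]$ be the vertices at distance
$k$ and $(N-1)k$ from $z$. The approach visits the vertices $(\pi_i(u_k),v_k)$ in
order, takes one step to $(x,v)$, and then follows $[v,s]$ in the second coordinate.
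Thus
\[
\ell_\Sigma(y)=m+1+d(v,s).
\]
\end{defi}

The construction is $K_i$-equivariant, so it does not depend on the chosen
translation. Its steps have bounded length, since $d(u_m,u)<N$.

\begin{lem}\label{lem:approach}
If $y$ and $y'$ are at bounded distance in a piece, their gates are at bounded
distance on $\Sigma$, and their approaches are close.
\end{lem}
\begin{proof}
In a tree, geodesics with endpoints at bounded distance are close. This settles the
case of tree pieces. In a product piece, $v$ is a Lipschitz function of $y$. So is
$u$, because $\pi_i(v)^{-1}v$ takes finitely many values. Hence $m$ varies by a
bounded amount. The vertices $v_k$ and $u_k$ lie on $[v,u]$ at distances $m-k$ and
$m+(N-1)k$ from $v$, so they also vary by a bounded amount. The final parts of the
approaches follow close geodesics of $S$.
\end{proof}

When a walk leaves a piece through a second seam, we sometimes modify its approach
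slightly. The purpose is to prevent the gate and the duration from changing at the
same moment.

\begin{defi}\label{def:crossing}
Let $\Sigma$ and $\Sigma'$ be distinct seams of a piece, and let $y\in\Sigma'$. The
\textbf{crossing} $\omega_{\Sigma,\Sigma'}(y)$ is a walk from a vertex of $\Sigma$
to $y$, defined as follows.
\begin{enumerate}
\item In a tree piece, it is $\omega_\Sigma(y)$.
\item In a product piece, if $\Sigma$ and $\Sigma'$ lie over the same sheet, it is
$\omega_\Sigma(y)$.
\item Otherwise, root the tree $\Sigma'$ at the vertex lying over the point of its
sheet nearest to the sheet of $\Sigma$. Let $y^{\ev}$ be $y$ if $y$ has even depth,
and its parent otherwise. Let $y^{\od}$ be $y$ if $y$ has odd depth or is the root,
and its parent otherwise. The crossing follows $\omega_\Sigma(y^{\ev})$, takes one
step to $y$, and waits there until its duration is $\ell_\Sigma(y^{\od})+3$.
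\end{enumerate}
\end{defi}

In case (3), the vertex $v$ of Definition~\ref{def:approach} is the same for all
vertices of $\Sigma'$. When $y$ moves along one edge of $\Sigma'$, the coordinate $x$
is multiplied on the right by one of the elements $\kappa$ used to define $\Lambda$.
So $u$ moves by at most $\Lambda$, the integer $m$ changes by at most $1$, and
$\ell_\Sigma(y)$ changes by at most $2$. The prescribed duration can therefore be
achieved.

\begin{lem}\label{lem:passing}
Let $y$ and $y'$ be adjacent on $\Sigma'$. Their crossings are close, and at least
one of the following holds:
\begin{itemize}
\item[(a)] they start at the same vertex,
\item[(b)] they start at adjacent vertices of $\Sigma$ and have the same duration.
\end{itemize}
\end{lem}
\begin{proof}
Closeness follows from Lemma~\ref{lem:approach}. We examine the three cases of
Definition~\ref{def:crossing}.

(1) If the edge $yy'$ lies in the subtree $\Sigma$, both durations are zero and (b)
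holds. Otherwise (a) holds.

(2) We have $\Sigma=\Delta_i$ and $\Sigma'=\{(x\pi_i(v),v)\mid v\in T_i\}$ for some
$x\neq1$. The vertices $y$ and $y'$ lie over adjacent $v$ and $v'$, with $u=xv$ and
$u'=xv'$. The element $x$ acts hyperbolically on $T_i$. If the edge $vv'$ lies on its
axis, then $[v',u']$ is the segment $[v,u]$ shifted by one edge along the axis, and (b)
holds. Otherwise, say that $v'$ is the farther from the axis. Then $[v',u']$ is
$[v,u]$ extended by one edge at each end, so $m'$ is $m$ or $m+1$. If $m'=m$, then (b)
holds. If $m'=m+1$, then (a) holds.

(3) Say that $y'$ is a child of $y$. If $y$ has even depth, then $y'^{\ev}=y^{\ev}$
and (a) holds. If $y$ has odd depth, then $y'^{\od}=y^{\od}$, so the durations are
equal. It remains to see that the gates of $y^{\ev}$ and $y'^{\ev}$ are then equal or
adjacent. These two vertices are at distance two on $\Sigma'$. They have the same
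$v$, and their vertices $u,u'$ satisfy $d(u,u')\leq2\Lambda$. By symmetry, suppose
that $d(v,u)\leq d(v,u')$, so that $m\leq m'\leq m+1$. If $m'=0$, both gates are $v$.
Otherwise $d(v,u')\geq N$, and
\[
d(v,u')-m'\;\geq\;N-1\;\geq\;2\Lambda.
\]
The segments $[v,u]$ and $[v,u']$ have a common initial part of length at least
$d(v,u')-2\Lambda\geq m'$. Both gates lie on it, at distances $m$ and $m'$ from $v$.
\end{proof}

Let $o$ be the vertex $1$ of the tree piece $Z_0$ stabilized by $E$. We treat
$\Sigma_0=\{o\}$ as an additional seam of $Z_0$, so that approaches and crossings
from $\Sigma_0$ are geodesics from $o$. Lemma~\ref{lem:passing} holds for it, with
alternative (a).

\begin{defi}
Let $Z_0,\dots,Z_n$ be the pieces along a geodesic of the Bass--Serre tree, and let
$\Sigma_j$ be the seam between $Z_{j-1}$ and $Z_j$. For $z\in\Sigma_j$, we define a
walk $V_j(z)$ from $o$ to $z$, seen in $Z_j$. The walk $V_0(o)$ has duration zero. For
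$j\geq1$, the walk $V_j(z)$ consists of $V_{j-1}(z^-)$, then the crossing
$\omega_{\Sigma_{j-1},\Sigma_j}(z)$, then the bridge at $z$. Here $z^-$ is the start
of that crossing. The \textbf{canonical walk} $W(y)$ to a vertex $y$ of $Z_n$ is
$V_n(z_{\Sigma_n}(y))$ followed by $\omega_{\Sigma_n}(y)$.
\end{defi}

\begin{prop}\label{prop:close}
If $y$ and $y'$ are at bounded distance in $X$, then $W(y)$ and $W(y')$ are close.
\end{prop}
\begin{proof}
We first show that $V_n(z)$ and $V_n(z')$ are close whenever $z$ and $z'$ are adjacent
on $\Sigma_n$, with constants independent of $n$. Apply Lemma~\ref{lem:passing} to
their crossings, starting from the last ones and going backwards. We find alternative
(b) until alternative (a) occurs, in $Z_0$ at the latest. Before the piece where (a)
occurs, the two walks coincide. Inside it, they are close, and they leave it with a
bounded difference in time. In all later pieces, their crossings are close and have
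\emph{equal} durations, so this difference stays the same. As steps are bounded, the
walks are close.

For the proposition, it is enough to treat adjacent $y$ and $y'$. If they lie in the
same piece, their gates are at bounded distance on the seam by
Lemma~\ref{lem:approach}. We apply the preceding paragraph a bounded number of times,
and then use the closeness of the approaches.

Otherwise they are joined by a bridge, say with $y\in Z_n$ and $y'\in Z_{n+1}$. Then
$y'$ is its own gate and its approach has duration at most $1$. So $W(y')$ consists
of $W(y)$, or of $W(y^{\ev})$ in case (3), followed by a bounded number of steps.
Since $y^{\ev}$ is at bounded distance from $y$ in $Z_n$, the previous case applies.
\end{proof}

\subsection{Regularity}\label{sec:regular}
Let $D$ bound the lengths of the steps of canonical walks. Our alphabet is the finite
set of $G$-orbits of ordered pairs of vertices of $X$ at distance at most $D$. Every
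canonical walk spells a word. Because the action is free, a walk is determined by its
word and its initial vertex.

\begin{prop}\label{prop:regular}
The set $L$ of words spelled by the walks $W(\gamma o)$, for $\gamma\in G$, is regular.
\end{prop}
\begin{proof}
These walks are exactly the concatenations of a crossing from $\Sigma_0$, a bridge, a
crossing, a bridge, and so on, ending with an approach to a vertex of $Go$; or else
they consist of a single such approach from $\Sigma_0$. Each crossing is taken between
the two distinct seams determined by the bridges around it. Indeed, distinctness
ensures that the pieces follow a geodesic of the Bass--Serre tree.

The letter of a bridge specifies its direction, an index $i$ and a vertex of
$\Gamma_i$. By equivariance, it suffices to fix the letters of two consecutive bridges
and to show that the words of the crossings allowed between them form a regular set,
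and likewise at the two ends of the walk. We may use non-deterministic automata.

In a tree piece, a crossing or an approach is a reduced edge path whose first edge, if
there is one, is not in the incoming seam. The letter of the incoming bridge
determines which first edges are allowed. The two seams are distinct unless the path
is empty and the outgoing bridge is the reverse of the incoming one. These conditions
are regular. They cover both ends of the walk, since $Go$ lies in tree pieces.

Consider now a product piece entered at $z\in\Delta_i$. Use the notation of
Definition~\ref{def:approach}, and let $\mu$, $\nu$, $\xi$ be the images of $[z,v]$,
$[z,u]$, $[v,s]$ in $\Gamma_1\vee\Gamma_2$. The approaches with gate $z$ correspond
bijectively to the triples satisfying the following conditions.
\begin{itemize}
\item The paths $\mu$ and $\nu$ lie in $\Gamma_i$, start at the image of $z$ and end
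at the same vertex, and $\mu^{-1}\nu$ is reduced.
\item If $\mu$ has length $m$, then $\nu$ has length $(N-1)m+r$ with $0\leq r<N$.
\item The path $\xi$ is reduced, starts at the end of $\mu$, and does not begin with
an edge of $\Gamma_i$.
\end{itemize}
To recover $y$ from such a triple, lift the paths and put $y=(\pi_i(u),s)$. An
automaton can guess one edge of $\mu$ and $N-1$ edges of $\nu$ at each step, then the
last $r$ edges of $\nu$, and then the edges of $\xi$ one by one. The edges guessed at
a step, together with the current vertices of the quotient graphs, determine the
letter of that step. All three conditions are checked with finite memory.

Case (2) of Definition~\ref{def:crossing} occurs when $\xi$ is empty and the outgoing
bridge has index $i$. The seams are then distinct precisely when $u\neq v$, that is,
when $\nu$ is non-empty.

In case (3), let $j$ be the index of the outgoing bridge, and let the triple describe
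the approach to $y^{\ev}$. The sheets are distinct precisely when $\xi$ is non-empty
or $j\neq i$. The depth of $y^{\ev}$ is the length of the longest terminal part of
$\xi$ in $\Gamma_j$, and the automaton checks that it is even. It then guesses whether
$y$ is $y^{\ev}$ or one of its children, and which one.

It remains to determine the waiting time, that is,
$\ell_\Sigma(y^{\od})-\ell_\Sigma(y^{\ev})$. This is zero if $y$ is the root.
Otherwise $y^{\od}$ is the chosen child or the parent of $y^{\ev}$. The automaton knows
the corresponding edge of $\Gamma_j$, and hence the change in $d(v,s)$. Together with
the image of $v$ in $\Gamma_i$, this edge also determines the image of the path, of
length at most $\Lambda$, along which $u$ moves. The change in $d(v,u)$ can be read off
from this path and the last $\Lambda$ edges of $\mu^{-1}\nu$, or all its edges if it is
shorter. These edges belong to $\nu$, because $N-1\geq\Lambda$. The change in $m$ then
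follows from $r$. Only finite memory is needed.
\end{proof}

\begin{thm}\label{thm:automatic}
For all injective morphisms $g_1,g_2:A\to E$, the group $G(g_1,g_2)$ is automatic.
\end{thm}
\begin{proof}
Choose representatives of the orbits of vertices of $X$, including $o$. Let
$[y]\in G$ be the element carrying the appropriate representative to $y$. Evaluate the
letter of a pair $(y,y')$ as $[y]^{-1}[y']$. These values form a symmetric generating
set of $G$, and the word of $W(\gamma o)$ has value $\gamma$. So the regular language
$L$ maps bijectively onto $G$. The map $y\mapsto[y]$ is Lipschitz, and it sends a walk
from $o$ to the path in the Cayley graph labeled by its word. If $\gamma$ and
$\gamma'$ differ on the right by a generator, then $\gamma o$ and $\gamma'o$ are at
bounded distance. We conclude by Proposition~\ref{prop:close} and the criterion
recalled above.
\end{proof}

\subsection{The isomorphism problem}\label{sec:main}
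We can now combine the three constructions.

\begin{thm}\label{thm:main}
There is no algorithm which, given finite presentations of two automatic groups,
decides whether they are isomorphic. This remains true for torsion-free automatic
groups with a finite two-dimensional classifying space.
\end{thm}
\begin{proof}
From an instance $(f_1,f_2,c)$ of the problem in Theorem~\ref{thm:equation}, we can
compute the two Stallings graphs, a suitable prime $p$, and finite presentations of
$G_1$ and $G_c$. These groups are automatic by Theorem~\ref{thm:automatic}. They are
torsion-free and have finite two-dimensional classifying spaces, as noted in
Section~\ref{sec:groups}. By Theorem~\ref{thm:iso}, they are isomorphic if and only if
the equation has a solution.
\end{proof}

\begin{rem}
The problem remains undecidable when automatic structures are supplied with the
presentations, since one can be computed from any finite presentation of an automatic
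group~\cite[Chapter~5]{ECHLPT}.
\end{rem}

\section{Conclusion and future work}
An isomorphism between automatic groups can hide an arbitrarily long computation. In
our examples, the computation is the element by which the isomorphism conjugates the
letter $\tau$, and the closing property guarantees that this element describes a
forward run.

Our canonical walks are built backwards from their endpoint. They control
multiplication on the right only, and we do not claim that the groups $G(g_1,g_2)$ are
biautomatic or CAT(0). The isomorphism problem for those two classes is not settled
here. It would be interesting to decide whether every $G(g_1,g_2)$ is biautomatic. A
positive answer would extend Theorem~\ref{thm:main} to biautomatic groups, and a
negative one would give an automatic group which is not biautomatic.

\end{document}
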